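# Simple Lebesgue spectrum for actions of free and hyperbolic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every countable torsion-free acylindrically hyperbolic group $G$, for instance the free group $F_2$, is shown to have a free probability preserving action with simple Lebesgue spectrum. Every finite Lebesgue multiplicity is realized as well. The action with simple spectrum is mixing and has 2-fold minimal self-joinings, but it is not mixing on three sets. As a by-product, $G$ is the multiplicative group of a near-field.

## 0. Introduction

Our starting point is Banach's question, posed here for an arbitrary acting group.

**Problem 1.** *Which countably infinite groups have a free probability preserving action with simple Lebesgue spectrum?*

We concentrate on the following case of it.

**Problem 2.** *Does a finitely generated non-amenable group, such as $F_2$, have such an action?*

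Let $T=(T_g)_{g\in G}$ be a measure preserving action of $G$ on a standard probability space $(X,\mu)$. Its Koopman representation is given by $U_T(g)\varphi:=\varphi\circ T_g^{-1}$. The action

- has *Lebesgue spectrum of multiplicity $N$* if the restriction of $U_T$ to the space $L^2_0(X,\mu)$ of zero mean functions is the sum of $N$ copies of the left regular representation of $G$;
- has *simple Lebesgue spectrum* if this holds with $N=1$, that is, if the translates of one function form an orthonormal basis of $L^2_0(X,\mu)$;
- is *mixing on $n$ sets* if $\mu(T_{g_1}A_1\cap\dots\cap T_{g_n}A_n)\to\mu(A_1)\cdots\mu(A_n)$ for all measurable $A_1,\dots,A_n$ whenever $g_i^{-1}g_j\to\infty$ for all $i\ne j$.

Lebesgue spectrum implies *mixing*, which means mixing on two sets. Bernoulli actions have Lebesgue spectrum of infinite multiplicity, so the difficulty lies in making the multiplicity finite. We refer to [KL] for the history of the case $G=\mathbb Z$, and to [Kec, Appendix H] for the question of which representations of a countable group are Koopman representations. Simple Lebesgue spectrum is known to occur in the following cases:

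- $G$ is the multiplicative group of a countably infinite field, division ring or near-field, acting on the dual of the additive group (this is folklore);
- $G=\mathbb Z$, according to the recent preprint [OA1].

We know of no earlier example, of any finite multiplicity, for a finitely generated non-amenable group.

An isometric action on a metric space is *acylindrical* if for each $\epsilon>0$ there is $K$ such that any two points at distance at least $K$ are both moved by at most $\epsilon$ by no more than $K$ group elements. A group is *acylindrically hyperbolic* if it is not virtually cyclic and acts acylindrically, with unbounded orbits, on a Gromov hyperbolic geodesic space [Os]. This class contains the non-Abelian free groups, all non-elementary hyperbolic groups (some of which have property (T)), the mapping class groups of closed surfaces of positive genus, and $\operatorname{Out}(F_n)$ for $n\ge2$. It is closed under passing to subgroups of finite index.

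Our first main result answers Problem 2.

**Theorem 0.1.** *Let $G$ be a countable torsion-free acylindrically hyperbolic group, and let $N$ be a positive integer. Then $G$ has a free action by automorphisms of the compact group $(\mathbb Z/2\mathbb Z)^{\mathbb N}$, with Haar measure, that has Lebesgue spectrum of multiplicity $N$.*

The proof resembles a construction in Danilenko's paper on the Heisenberg group [Da]. There an action is built step by step so that a single tower exhausts the space. In [Da, Theorem 5.1], following Ryzhikov, the spacers grow so fast that a given group element creates at most one overlap between copies of the preceding tower.

Those towers are Følner sets, which our groups do not have. Our construction takes place on the dual side. The tower here is the orbit of a character. At each step we put one more character into the tower by declaring it equal to the translate of the base character by a very long spacer. An "at most one overlap" lemma (Lemma 3.4) shows that the tower does not collapse.

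Three ingredients have precedents. Relations that equate a sum of group elements with one long word are used by Atkarskaya, Kanel-Belov, Plotkin and Rips [AKPR], in the much harder setting of two-sided ideals. Farthest-point arguments in group rings, like that of Lemma 3.3, appear in [De] and [AD]. Our spacers are small cancellation words of a standard kind.

As in [Da], we also describe the self-joinings of the action. An *$n$-fold self-joining* of $T$ is a probability measure on $X^n$ that is invariant under the diagonal action and has all marginals equal to $\mu$ (see [dJR]).

**Theorem 0.2.** *For $N=1$, the action $T$ in Theorem 0.1 can be chosen with the following properties.*

1. *Every 2-fold self-joining of $T$ is a convex combination of the diagonal measure and $\mu\times\mu$. In particular, $T$ has trivial centralizer and no non-trivial proper factors.*
2. *$T$ is mixing but not mixing on three sets. It has a pairwise independent 3-fold self-joining other than $\mu\times\mu\times\mu$.*
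3. *The only ergodic $T$-invariant Borel probability measures are $\mu$ and the point mass at the identity.*

Failure of multiple mixing is not new by itself: see [Le] for $\mathbb Z^2$ and [BG] for free groups. For $\mathbb Z$ it cannot happen, according to the preprint [OA2]. What is new here is that it occurs together with simple Lebesgue spectrum and 2-fold minimal self-joinings. Neither [OA1] nor [OA2] is used in our proofs.

The construction also has an algebraic consequence. A *near-field* satisfies the axioms of a division ring, except that only the distributive law $a(b+c)=ab+ac$ is required (together with $0\cdot a=0$). Its affine group is sharply 2-transitive. The first infinite finitely generated sharply 2-transitive groups were found in [AG], and they do not come from near-fields. To our knowledge the following question was open.

**Problem 3.** *Can an infinite near-field have a finitely generated multiplicative group?*

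**Corollary 0.3.** *Every countable torsion-free acylindrically hyperbolic group is the multiplicative group of a near-field of characteristic 2. In particular, there is an infinite near-field whose multiplicative group and affine group are finitely generated.*

For groups with torsion we obtain a weaker statement.

**Corollary 0.4.** *A countable virtually torsion-free acylindrically hyperbolic group has a free ergodic action whose Koopman representation is the sum of a finite dimensional representation and one copy of the regular representation.*

Problem 1 in full generality is not settled here.

Sections 1 and 2 contain preliminaries on algebraic actions and on spacers. Theorem 0.1 is proved in Section 3, Theorem 0.2 in Section 4, and the corollaries in Section 5. Section 6 collects remarks and questions.

## 1. Algebraic actions and their Koopman representations

Let $G$ be a countably infinite group. Denote by $R$ the set of finite subsets of $G$, with symmetric difference as addition. The group $G$ acts on $R$ by left translations. With the product
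$$
f\cdot r:=\sum_{x\in f}xr,
$$
$R$ is the group algebra of $G$ over the field with two elements. By an *ideal* we always mean a left ideal, that is, a $G$-invariant subgroup of $R$. We call an ideal $I$ *free* if
$$
A+yA\in I\ \text{ and }\ y\ne1\quad\Longrightarrow\quad A\in I .
$$
Equivalently, $G$ acts freely on the non-zero elements of $M:=R/I$.

Let $X:=\operatorname{Hom}(M,\{\pm1\})$, and let $\mu$ be its Haar probability measure. The group $G$ acts on $X$ by the automorphisms $(T_g\xi)(w):=\xi(g^{-1}w)$. The characters $\chi_w(\xi):=\xi(w)$, $w\in M$, form an orthonormal basis of $L^2(X,\mu)$, and
$$
U_T(g)\chi_w=\chi_{gw}.\tag{1-1}
$$

**Lemma 1.1.** *Let $I\ne R$ be a free ideal, and let $G$ have exactly $N$ orbits in $M\setminus\{0\}$. Then $X$ is isomorphic to $(\mathbb Z/2\mathbb Z)^{\mathbb N}$, the action $T$ is free, and $T$ has Lebesgue spectrum of multiplicity $N$.*

*Proof.* Non-zero elements of $M$ have infinite orbits, so $M$ is a countably infinite vector space over $\mathbb Z/2\mathbb Z$. This gives the first claim.

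If $g\neq1$, the map $w\mapsto w+gw$ is injective. The fixed points of $T_g$ form the annihilator of its infinite image. This is a closed subgroup of infinite index, hence a null set.

The last claim follows from (1-1), since each orbit in $M\setminus\{0\}$ spans a copy of the regular representation. ∎

## 2. Trees and spacers

In Sections 2–4, $G$ is a countable torsion-free acylindrically hyperbolic group. We use two published facts.

**Fact 2.1** ([Ba], [Ker]). *There is a generating set of $G$, possibly infinite, whose Cayley graph is unbounded and quasi-isometric to a tree, and on which $G$ acts acylindrically. If $d$ is the corresponding left-invariant word metric, then there are a simplicial tree $\mathcal T$ with path metric $\rho$, a map $\tau$ from $G$ to the vertices of $\mathcal T$, and an integer $C\ge0$ such that*
$$
|\rho(\tau(x),\tau(y))-d(x,y)|\le C\qquad\text{for all }x,y\in G.\tag{2-1}
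$$

The first sentence is Balasubramanya's theorem. The second is Kerr's theorem that every quasi-tree is $(1,C)$-quasi-isometric to a simplicial tree. We do not assume that $G$ acts on $\mathcal T$.

**Fact 2.2** ([Os, Theorem 1.1], [BF, Proposition 6], [DGO, Section 6.1]). *There are an element $a\in G$ and a virtually cyclic subgroup $E\ni a$ with the following properties. The map $n\mapsto a^n$ is a quasi-isometric embedding of $\mathbb Z$ into $(G,d)$. For each $K>0$, the sets*
$$
\{z\in E\mid d(z,yE)\le K\},\qquad y\in G\setminus E,
$$
*have uniformly bounded diameter.*

If $G$ is free, both facts are elementary. One takes the Cayley tree, $C=0$, and a basis element $a$.

Since $G$ is torsion-free, $E$ is infinite cyclic. We may assume that $a$ generates it. Fix $s\in G\setminus E$. Then
$$
E\cap sEs^{-1}=\{1\}.\tag{2-2}
$$
Indeed, an element $z$ of this intersection satisfies $d(z,sE)\le d(1,s)$. So the intersection is bounded by Fact 2.2, whereas non-trivial subgroups of $E$ are unbounded.

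For $y\in G$, the sequence $(\tau(ya^n))_{n\in\mathbb Z}$ is a quasi-geodesic in $\mathcal T$ with constants independent of $y$. It is therefore at uniformly bounded Hausdorff distance from a unique bi-infinite geodesic, which we call the *line* of the coset $yE$. By Fact 2.2 and (2-1), there is $\kappa$ such that the lines of two different cosets have at most $\kappa$ edges in common.

Given $g\in G$, we call the segment
$$
\beta(x):=[\tau(x),\tau(xg)]\subset\mathcal T
$$
the *bar* of $x\in G$.

**Definition 2.3.** Let $\ell$ be a positive integer. An element $g$ is an *$\ell$-spacer* if

- (S1) every bar has length at least $20\ell$, and
- (S2) for $x\ne x'$, the bars $\beta(x)$ and $\beta(x')$ have at most $\ell$ edges in common.

**Lemma 2.4.** *There are $\ell$-spacers for arbitrarily large $\ell$.*

*Proof.* Put $q:=220$, and let $Q$ be a large integer. Below, $O(1)$ denotes a quantity bounded independently of $Q$, $x$ and $x'$. Choose exponents $n_i$ with
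$$
d(1,a^{n_i})=(q+i)Q+O(1),\qquad 1\le i\le q .
$$
Set $p_1:=1$, $p_{i+1}:=p_ia^{n_i}s$, $g:=p_{q+1}$ and $\ell:=11qQ$.

Fix $x\in G$, and let $L_i$ be the line of $xp_iE$. Both ends of the segment $\sigma_i:=[\tau(xp_i),\tau(xp_{i+1})]$ are within $O(1)$ of $L_i$. Thus $\sigma_i$ has length $(q+i)Q+O(1)$ and lies in $L_i$ apart from $O(1)$ edges.

The cosets $xp_iE$ and $xp_{i+1}E$ are different, so $\sigma_i$ and $\sigma_{i+1}$ share $O(1)$ edges. For large $Q$, deleting these common parts from the concatenation of the $\sigma_i$ leaves a path without backtracking. This path is $\beta(x)$.

Hence $\beta(x)$ is divided into consecutive *blocks* $b_1,\dots,b_q$. The block $b_i$ has length $(q+i)Q+O(1)$ and lies in $L_i$ apart from $O(1)$ edges. The total length exceeds $q^2Q=20\ell$, which proves (S1).

Now suppose that $\beta(x)$ and $\beta(x')$ share more than $\ell$ edges. Denote the blocks and lines of $x'$ by $b'_j$ and $L'_j$. Every block is shorter than $\ell/5$, so the common segment contains four consecutive blocks $b_{i-1},b_i,b_{i+1},b_{i+2}$.

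Some block $b'_j$ shares at least $Q$ edges with $b_i$. Then $L_i$ and $L'_j$ share more than $\kappa$ edges, and therefore
$$
xp_iE=x'p_jE .
$$
The neighbours of $b'_j$ belong to other cosets, so they share $O(1)$ edges with $b_i$. Thus $b_i\subset b'_j$ apart from $O(1)$ edges. In the same way, $b_{i-1}$ and $b_{i+1}$ share $O(1)$ edges with $b_j'$. Since both of them lie in $\beta(x')$, it follows that $b'_j\subset b_i$ apart from $O(1)$ edges. Comparing lengths gives $j=i$, so $x^{-1}x'\in p_iEp_i^{-1}$.

The same argument applies to $b_{i+1}$. Hence
$$
x^{-1}x'\in p_iEp_i^{-1}\cap p_{i+1}Ep_{i+1}^{-1}.
$$
This intersection is conjugate to $E\cap sEs^{-1}$, so $x=x'$ by (2-2). ∎

## 3. Actions with Lebesgue spectrum of finite multiplicity

For $A\in R$, let $\operatorname{hull}(A)$ be the smallest subtree of $\mathcal T$ containing $\tau(A)$. Diameters of subsets of $G$ refer to $d$.

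**Definition 3.1.** An ideal $I$ is *good* if $\{1\}\notin I$, $I$ is free, and there is an integer $D\ge1$ with the following *locality* property:

> if $A+B\in I$, and $\tau(A)$ and $\tau(B)$ lie in two subtrees at distance at least $D$, then $A\in I$.

A good ideal contains no singleton. The zero ideal is good with $D=1$; it is free because $G$ is torsion-free.

**Lemma 3.2.** *Let $I$ be good and $B\in R$. If $d(1,h)$ is large enough, then $\{1,h\}+kB\notin I$ for all $k\in G$.*

*Proof.* For $B=\emptyset$ this follows from freeness. Otherwise $\tau(kB)$ lies in a ball of radius $\operatorname{diam}B+C$ about some vertex $w$.

In a tree, one of the two vertices $\tau(1)$, $\tau(h)$ is at distance at least $\frac12\rho(\tau(1),\tau(h))$ from the segment joining the other one to $w$. For large $d(1,h)$, that vertex is at distance at least $D$ from the $(\operatorname{diam}B+C)$-neighbourhood of this segment. If $\{1,h\}+kB$ were in $I$, locality would put a singleton in $I$. ∎

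We now describe one step of the construction. Up to the end of Proposition 3.5, the following data are fixed:

- a good ideal $I$ with locality constant $D$;
- a set $m\in R$ such that $m\notin I$ and $m+\{x\}\notin I$ for every $x\in G$;
- an integer $\Delta\ge\operatorname{diam}(m\cup\{1\})$, and $\delta:=\Delta+C$;
- an $\ell$-spacer $g$ with $\ell\ge D+2\delta$.

We put
$$
r:=m+\{g\},\qquad J:=I+R\cdot r .
$$
Thus $W\in J$ if and only if $W+f\cdot r\in I$ for some $f\in R$.

We have $xr=xm+\{xg\}$. We call $xm$ the *load* of $\beta(x)$ at its end $\tau(x)$, and $\{xg\}$ the load at its end $\tau(xg)$. So $f\cdot r$ is the sum of all loads of the bars $\beta(x)$, $x\in f$. Loads have two properties.

- (L1) $\tau$ maps each load into the ball of radius $\delta$ about its end.
- (L2) No load is in $I$, and no sum of two loads of bars $\beta(x)$, $\beta(x')$ with $x\neq x'$ is in $I$.

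In (L2), the sums $xm+x'm$ and $\{xg\}+\{x'g\}$ are excluded by freeness. The mixed sums are excluded by the choice of $m$.

**Lemma 3.3.** *Let $W+f\cdot r\in I$, and let $P$ be a non-empty subtree containing $\tau(W)$. Then for every $x\in f$, the intersection $\beta(x)\cap P$ is a segment of length at least $14\ell$.*

*Proof.* By (S1), it suffices to show that all ends of the bars $\beta(x)$, $x\in f$, are within $3\ell$ of $P$. Let $w$ be an end at maximal distance from $P$, and suppose that this distance exceeds $3\ell$.

On the geodesic from $w$ to $P$, take the vertices $z$ and $z'$ at distances $\ell$ and $3\ell$ from $w$. Let $Z$ be the set of vertices whose geodesic to $P$ passes through $z$. Define $Z'\supset Z$ in the same way, using $z'$.

By the choice of $w$, every end in $Z'$ is within $3\ell$ of $z'$. By (S1), no bar has both ends in $Z'$. A bar with an end in $Z$ therefore contains the segment $[z,z']$, which has $2\ell$ edges. By (S2), only one bar has an end in $Z$, and only one of its ends lies there.

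The complement of $Z$ is a subtree. It contains $P$ and all the other ends, and it is at distance $\ell+1$ from $w$. By (L1), $\tau$ maps $W$ and all the other loads into the $\delta$-neighbourhood of this subtree. It maps the load at $w$ into the $\delta$-ball about $w$. These two subtrees are at distance at least $\ell+1-2\delta\ge D$. By locality, the load at $w$ is in $I$, contrary to (L2). ∎

For the next lemma, suppose that
$$
A+B+f\cdot r\in I,
$$
where $A$ and $B$ are non-empty and have disjoint hulls. Identify the shortest segment from $\operatorname{hull}(A)$ to $\operatorname{hull}(B)$ with an interval $[0,S]$, so that $0\in\operatorname{hull}(A)$. The *coordinate* of a vertex of $\mathcal T$ is its nearest point in $[0,S]$.

For $x\in f$, let $u(x)\le v(x)$ be the coordinates of the ends of $\beta(x)$. If $u(x)<v(x)$, then $\beta(x)$ contains $[u(x),v(x)]$. We call $x$ *long* if $v(x)-u(x)\ge4\ell$. Only bars of elements of $f$ are considered in the lemma.

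**Lemma 3.4.**

1. *Let $t$ be an integer with $0\le t\le S-\ell$ such that no end has its coordinate in $(t,t+\ell)$. Then the sum of $A$ and all loads at ends with coordinate at most $t$ belongs to $I$.*
2. *If $x\in f$ is not long, then $[u(x),v(x)]$ is contained in $[0,4\ell]$ or in $[S-4\ell,S]$.*
3. *At most one element of $f$ is long.*

*Proof.* (1) By (L1), the set $A$ and the indicated loads are mapped into the subtree of vertices with coordinate at most $t+\delta$. The set $B$ and the remaining loads are mapped into the subtree of vertices with coordinate at least $t+\ell-\delta$. These subtrees are at distance at least $\ell-2\delta\ge D$, so locality applies.

(2) Apply Lemma 3.3 with $P=\operatorname{hull}(A)\cup[0,S]\cup\operatorname{hull}(B)$. If a vertex has its coordinate in $(0,S)$, then this coordinate is also its nearest point in $P$. Hence
$$
0<u(x)\le v(x)<S\quad\Longrightarrow\quad v(x)-u(x)\ge14\ell.\tag{3-1}
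$$
So an element that is not long has $u(x)=0$ or $v(x)=S$, and (2) follows.

(3) For a long $x$, call the open interval $(u(x)+\ell,\,v(x)-\ell)$ the *gap* of $x$. Its length is at least $2\ell$.

*No end has its coordinate in a gap.* Suppose that an end of $\beta(x')$ has coordinate $t$ in the gap of $x$. Then $x'\ne x$. Let $t'$ be the coordinate of the other end of $\beta(x')$. By (3-1), either $t'\in\{0,S\}$ or $|t-t'|\ge14\ell$. In each case the interval between $t$ and $t'$ shares at least $\ell+1$ edges with $[u(x),v(x)]$. This contradicts (S2).

Two more facts follow directly from (S2). The gaps of different long elements are disjoint. No bar other than $\beta(x)$ has ends on both sides of the gap of $x$.

Suppose now that there are two long elements. Choose long $x$ and $x'$ whose gaps are consecutive, with the gap of $x$ on the left. Let
$$
Y:=[v(x)-\ell,\ u(x')+\ell]\subset(0,S)
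$$
be the interval between the two gaps. Apply (1) with $t=u(x)+\ell$ and with $t=u(x')+\ell$, and add the results. We find that the sum of the loads at ends with coordinate in $Y$ belongs to $I$.

By the preceding facts, the right end of $\beta(x)$ and the left end of $\beta(x')$ have coordinates in $Y$, and their other two ends do not. A third bar with one end over $Y$ would have both ends over $Y$. By (3-1) it would be long, with its gap between those of $x$ and $x'$. This is excluded by the choice of $x$ and $x'$.

Thus the sum of one load of $\beta(x)$ and one load of $\beta(x')$ is in $I$, contrary to (L2). ∎

**Proposition 3.5.**

1. *Let $A,B\in R$ have diameter at most $\Delta$, and let $A+B+f\cdot r\in I$ with $f\ne\emptyset$. Then $f$ is a singleton $\{x\}$. The sets $A$ and $B$ are non-empty, and their hulls are at distance at least $4\ell$. Modulo $I$, one of $A$, $B$ is congruent to $xm$ and the other to $\{xg\}$.*
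2. *The ideal $J$ is good.*

*Proof.* (1) The hulls of $A$ and $B$ have diameter at most $\delta$. If one of them were empty, or if they met, then $\tau(A+B)$ would lie in a subtree of diameter at most $2\delta$. This contradicts Lemma 3.3. So we are in the setting of Lemma 3.4.

By Lemma 3.3, for $x\in f$ the bar $\beta(x)$ has at least $14\ell$ edges in $\operatorname{hull}(A)\cup[0,S]\cup\operatorname{hull}(B)$. At least $14\ell-2\delta\ge4\ell$ of them lie in $[0,S]$. Hence $S\ge 4\ell$, and every element of $f$ is long. By Lemma 3.4(3), $f=\{x\}$.

Lemma 3.4(1) with $t=u(x)$ shows that $A$ is congruent to the load at the left end of $\beta(x)$. Then $B$ is congruent to the other load.

(2) Taking $A=\{1\}$ and $B=\emptyset$ in (1), we see that $\{1\}\notin J$.

*Locality.* Every bar has length at most $\Lambda:=d(1,g)+C$. Let $A+B+f\cdot r\in I$, where $A$ and $B$ are non-empty and their hulls are at distance $S\ge\Lambda+10\ell$. By Lemma 3.4(2) and (3), the intervals $[u(x),v(x)]$, $x\in f$, are covered by $[0,4\ell]$, $[S-4\ell,S]$ and one further interval of length at most $\Lambda$.

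So there is an integer $t$ with $0\le t\le S-\ell$ such that $(t,t+\ell)$ meets none of them. By Lemma 3.4(1),
$$
A+f'\cdot r\in I,\qquad\text{where } f':=\{x\in f\mid v(x)\le t\}.
$$
Thus $A\in J$. If $A$ or $B$ is empty there is nothing to prove. Hence $J$ is local with constant $\Lambda+10\ell$.

*Freeness.* Let $A+yA\in J$ with $y\neq1$. Then $A+y^nA\in J$ for all $n$. If the sequence $d(1,y^n)$ is unbounded, the hulls of $A$ and $y^nA$ are arbitrarily far apart for suitable $n$. In that case $A\in J$ by locality.

Assume that $d(1,y^n)$ is bounded. Among all $A'$ congruent to $A$ modulo $J$, and all $f$ with
$$
A'+yA'+f\cdot r\in I,\tag{3-2}
$$
choose a pair for which $\#f$ is minimal.

Then $f$ contains no two elements $x$ and $y^nx$ with $n\ge1$. Indeed, we could otherwise replace $A'$ by $A'+\{x,yx,\dots,y^{n-1}x\}\cdot r$ and remove both $x$ and $y^nx$ from $f$. Since $y$ has infinite order, the set
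$$
f_n:=f+yf+\dots+y^{n-1}f
$$
has exactly $n\cdot\#f$ elements. Summing translates of (3-2), we obtain
$$
A'+y^nA'+f_n\cdot r\in I .
$$

We may assume that $A'\neq\emptyset$. The subtree $P_n:=\operatorname{hull}(A'\cup y^nA')$ is spanned by at most $2\#A'$ vertices, and its diameter is bounded independently of $n$. So it contains a bounded number of segments. By Lemma 3.3 and (S2), the segments $\beta(x)\cap P_n$, $x\in f_n$, are pairwise different. Hence $n\cdot\#f$ is bounded, which forces $f=\emptyset$.

Now (3-2) and the freeness of $I$ give $A'\in I$. Therefore $A\in J$. ∎

*Proof of Theorem 0.1.* Fix sets $V_1,\dots,V_N\in R$ with $V_1=\{1\}$ and $\#V_j=j$. Fix also an enumeration of $R$. Call a set *absorbed* by an ideal if, modulo that ideal, it is congruent to $\emptyset$ or to a translate of some $V_j$.

We construct good ideals $\{\emptyset\}=I_0\subset I_1\subset\cdots$ such that, for every $n$,

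$(*)$ the classes of $V_1,\dots,V_N$ in $R/I_n$ are non-zero and lie in different $G$-orbits.

For $n=0$ this holds because the $V_j$ have different cardinalities. Put $\Delta_0:=0$. Suppose that $I_{n-1}$ has been constructed, with locality constant $D_{n-1}$. We make four choices.

(a) By Lemma 3.2, some set $\{1,h\}$ is not absorbed by $I_{n-1}$. Let $m_n$ be the first set in the enumeration that is not absorbed by $I_{n-1}$.

(b) Using Lemma 3.2 again, choose distinct elements $h_{n,1},\dots,h_{n,n}\in G$ so far apart that
$$
\{1,h_{n,i}^{-1}h_{n,j}\}+\{k\}\notin I_{n-1}\qquad\text{for all } i\ne j\text{ and } k\in G.\tag{3-3}
$$
These elements are needed only in Section 4.

(c) Choose an integer $\Delta_n\ge\Delta_{n-1}$ which is at least as large as $\operatorname{diam}(m_n\cup\{1\})$, each $\operatorname{diam}V_j$, and $2n+\max_{i,j}d(h_{n,i},h_{n,j})$.

(d) By Lemma 2.4, choose an $\ell_n$-spacer $g_n$ with $\ell_n\ge D_{n-1}+2(\Delta_n+C)$.

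Set
$$
r_n:=m_n+\{g_n\},\qquad I_n:=I_{n-1}+R\cdot r_n .
$$
By Proposition 3.5(2), $I_n$ is good.

We check $(*)$ using Proposition 3.5(1). If $V_j\in I_n$, then $V_j\in I_{n-1}$, which is false. If $yV_i+V_j$ belongs to $I_n$ but not to $I_{n-1}$, then $yV_i$ or $V_j$ is congruent modulo $I_{n-1}$ to a translate of $m_n$. This is impossible, since $m_n$ is not absorbed by $I_{n-1}$. So $(*)$ passes from $n-1$ to $n$.

Let $I:=\bigcup_nI_n$. This ideal is free and satisfies $(*)$, because a violation of either property would already occur in some $I_n$. The set $m_n$ is absorbed by $I_n$, so by (a) every element of $R$ is eventually absorbed. Hence $G$ has exactly $N$ orbits on the non-zero elements of $R/I$. Lemma 1.1 completes the proof. ∎

## 4. Self-joinings of the action

Let $I$ be the ideal constructed in Section 3 for $N=1$. Put $M:=R/I$, and let $e\in M$ be the class of $\{1\}$. The map $k\mapsto ke$ is a bijection of $G$ onto $M\setminus\{0\}$.

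Given $h\ne1$ and $y$ in $G$, the elements $e+he$ and $ye+hye$ are non-zero. So there are unique $k,z\in G$ with
$$
e+he=ke,\qquad ye+hye=kze.\tag{4-1}
$$
We write $z=z(h,y)$.

**Lemma 4.1.** *Let $y\neq1$ and $d(1,y)\le n$. Let $h=h_{n,i}^{-1}h_{n,j}$ with $i\ne j$. Then $d(1,z(h,y))>n$.*

*Proof.* Suppose that $d(1,z)\le n$, where $k$ and $z$ are as in (4-1). Put
$$
A:=\{1,h\},\quad B:=\{k\},\quad A':=\{y,hy\},\quad B':=\{kz\}.
$$
Let $t$ be the least index for which both $A+B$ and $A'+B'$ belong to $I_t$. By (3-3), $t\ge n$. By choice (c), the sets $A\cup A'$ and $B\cup B'$ have diameter at most $\Delta_t$. There are $f,f'\in R$, not both empty, such that
$$
A+B+f\cdot r_t\in I_{t-1},\qquad A'+B'+f'\cdot r_t\in I_{t-1}.\tag{4-2}
$$

Suppose that $f\ne\emptyset$ and $f'=\emptyset$. By Proposition 3.5(1), the hulls of $A$ and $B$ are at distance at least $4\ell_t$. The hulls of $A'$ and $B'$ are then at distance at least $4\ell_t-2(\Delta_t+C)\ge D_{t-1}$. By locality, the singleton $B'$ lies in $I_{t-1}$, which is impossible. The case $f=\emptyset\ne f'$ is symmetric.

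Thus $f=\{x\}$ and $f'=\{x'\}$, again by Proposition 3.5(1). Adding the two relations in (4-2) and applying the same proposition to $A+A'$ and $B+B'$, we get $\#(f+f')\le1$. Hence $x=x'$.

A singleton is not congruent to $xm_t$ modulo $I_{t-1}$. So both $A$ and $A'$ are congruent to $xm_t$, and
$$
\{1,y\}+h\{1,y\}=A+A'\in I_{t-1}.
$$
By freeness, $\{1,y\}\in I_{t-1}$. By freeness once more, $\{1\}\in I_{t-1}$. This is a contradiction. ∎

*Proof of Theorem 0.2.* (1) Let $\nu$ be a 2-fold self-joining of $T$. For $w,w'\in M$ and $k\in G$, put
$$
\widehat\nu(w,w'):=\int\chi_w\otimes\chi_{w'}\,d\nu,\qquad c(k):=\widehat\nu(e,ke).
$$
By invariance, $\widehat\nu(ke,kze)=c(z)$. The functions $1\otimes\chi_{ke}$, $k\in G$, are orthonormal in $L^2(\nu)$. Bessel's inequality, applied to $\chi_e\otimes1$, gives $\sum_k c(k)^2\le1$. In particular,
$$
\epsilon_n:=\sup\{|c(k)|\mid d(1,k)>n\}\to0 .
$$

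Fix $y\ne1$ and $n\ge d(1,y)$. Consider the $\pm1$-valued functions
$$
\varphi_i:=\chi_{h_{n,i}e}\otimes\chi_{h_{n,i}ye},\qquad1\le i\le n .
$$
Each of them has integral $c(y)$. For $i\ne j$ and $h=h_{n,i}^{-1}h_{n,j}$, invariance and (4-1) give
$$
\int\varphi_i\varphi_j\,d\nu=\widehat\nu(e+he,\ ye+hye)=c(z(h,y)).
$$
By Lemma 4.1, this number has modulus at most $\epsilon_n$. Therefore
$$
c(y)^2\le\int\Big(\frac1n\sum_{i=1}^n\varphi_i\Big)^2d\nu\le\frac1n+\epsilon_n .
$$
Letting $n\to\infty$, we obtain $c(y)=0$.

Put $\theta:=c(1)$. We have shown that $\widehat\nu(w,w')=0$ for $w\ne w'$, and that $\widehat\nu(w,w)=\theta$ for $w\ne0$. Hence
$$
\nu=\theta\,\mu_{\rm diag}+(1-\theta)\,\mu\times\mu .
$$
The two measures on the right are mutually singular, so $0\le\theta\le1$.

A transformation commuting with $T$ defines a self-joining carried by its graph. This forces $\theta=1$, so the transformation is the identity.

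For a factor of $T$, apply the result to the relatively independent self-joining over it. The conditional expectation onto the factor then acts on $L^2_0(X,\mu)$ as multiplication by $\theta$. Since it is a projection, $\theta\in\{0,1\}$. So the factor is either trivial or the whole system.

(2) Mixing follows from Theorem 0.1. For $h\ne1$, define $k(h)\in G$ by $e+he=k(h)e$. The map $h\mapsto k(h)$ is injective, and $h^{-1}k(h)=k(h^{-1})$. So $h$, $k(h)$ and $h^{-1}k(h)$ all tend to infinity as $h\to\infty$.

Let $A:=\{\xi\mid\chi_e(\xi)=-1\}$. Then $\mu(A)=1/2$. Since $\chi_e\chi_{he}\chi_{k(h)e}=1$, we have
$$
A\cap T_hA\cap T_{k(h)}A=\emptyset .
$$
Thus $T$ is not mixing on three sets. The Haar measure of the subgroup $\{(\xi_1,\xi_2,\xi_3)\mid\xi_1\xi_2\xi_3=1\}$ of $X^3$ is a pairwise independent self-joining that is not the product measure.

(3) The Fourier transform of an invariant probability measure on $X$ is constant on the single orbit $M\setminus\{0\}$. So the measure is a convex combination of $\mu$ and the point mass at the identity. ∎

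## 5. Near-fields and induced actions

*Proof of Corollary 0.3.* Take $M$ and $e$ as in Section 4. Define a multiplication on $M$ by
$$
0\cdot w:=0,\qquad (ke)\cdot w:=kw\qquad(k\in G,\ w\in M).
$$
The bijection $k\mapsto ke$ is an isomorphism of $G$ onto $(M\setminus\{0\},\cdot)$. The law $a(b+c)=ab+ac$ holds because $G$ acts by additive automorphisms. Thus $M$ is a near-field of characteristic 2.

Its affine group $M\rtimes G$ is generated by $G$ and the translation by $e$. For $G=F_2$, both groups are finitely generated. ∎

*Proof of Corollary 0.4.* Let $H$ be a torsion-free subgroup of finite index in the given group $G$. Then $H$ is acylindrically hyperbolic. Take the action of $H$ on $X$ given by Theorem 0.1 with $N=1$, and induce it to an action of $G$ on $(G/H)\times X$.

The induced action is free. Its Koopman representation is induced from $\mathbb C\oplus\ell^2(H)$, so it is equivalent to $\ell^2(G/H)\oplus\ell^2(G)$. The invariant vectors of this representation form a one-dimensional space, so the action is ergodic. ∎

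## 6. Concluding remarks and open problems

1. The actions in Theorem 0.1 have zero Rokhlin entropy. Indeed, a free ergodic action of positive Rokhlin entropy has a non-trivial Bernoulli factor [Se]. Its Koopman representation therefore contains infinitely many copies of the regular representation. Comparing von Neumann dimensions, we see that this is impossible for finite $N$.

2. The absence of torsion cannot simply be dropped from Theorem 0.1. Let $G=(\mathbb Z/2\mathbb Z)^2*(\mathbb Z/3\mathbb Z)$. Suppose that $G$ acts by automorphisms of an infinite compact metrizable Abelian group, with dual $M$, and that the action has Lebesgue spectrum of finite multiplicity.

   Non-zero characters then have finite stabilizers, of order at most 4. Each orbit contributes at least $1/4$ to the von Neumann dimension, so there are finitely many orbits. Involutions in $G$ have finite centralizers, so each involution $t$ fixes only finitely many characters. Since $w+tw$ is fixed by $t$, it follows that $t$ acts as $-1$ on a subgroup of finite index in $M$. The product of two distinct commuting involutions is then an involution with infinitely many fixed characters, a contradiction.

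   Does this group have a non-algebraic action with simple Lebesgue spectrum? The same question can be asked for $PSL_2(\mathbb Z)$.

3. Does $F_2$ have an action with simple Lebesgue spectrum that is mixing on $n$ sets for every $n$?

4. Problem 1 is left open here for $F_2\times F_2$, for $\mathbb Z\times F_2$, and for lattices of higher rank. These groups do not have the spacers of Section 2.

5. The ideal built in Section 3 is one-sided, so Corollary 0.3 gives only one distributive law. It says nothing about whether an infinite division ring can have a finitely generated multiplicative group.

## References

[AG] S. André and V. Guirardel, *Finitely generated simple sharply 2-transitive groups*, Compos. Math. 160 (2024).

[AKPR] A. Atkarskaya, A. Kanel-Belov, E. Plotkin and E. Rips, *Construction of a quotient ring of $\mathbb Z_2\mathcal F$ in which a binomial $1+w$ is invertible using small cancellation methods*, Contemp. Math. 726 (2019).

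[AD] G. Avramidi and T. Delzant, *Group rings and hyperbolic geometry*, preprint, 2023.

[Ba] S. Balasubramanya, *Acylindrical group actions on quasi-trees*, Algebr. Geom. Topol. 17 (2017).

[BG] V. Bergelson and A. Gorodnik, *Ergodicity and mixing of non-commuting epimorphisms*, Proc. London Math. Soc. 95 (2007).

[BF] M. Bestvina and K. Fujiwara, *Bounded cohomology of subgroups of mapping class groups*, Geom. Topol. 6 (2002).

[DGO] F. Dahmani, V. Guirardel and D. Osin, *Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces*, Mem. Amer. Math. Soc. 245 (2017).

[Da] A. I. Danilenko, *Mixing actions of the Heisenberg group*, Ergodic Theory Dynam. Systems 34 (2014). Theorem numbers refer to the arXiv version of December 2011.

[dJR] A. del Junco and D. Rudolph, *On ergodic actions whose self-joinings are graphs*, Ergodic Theory Dynam. Systems 7 (1987).

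[De] T. Delzant, *Sur l'anneau d'un groupe hyperbolique*, C. R. Acad. Sci. Paris 324 (1997).

[KL] A. Kanigowski and M. Lemańczyk, *Spectral theory of dynamical systems*, arXiv:2006.11616.

[Kec] A. S. Kechris, *Global aspects of ergodic group actions*, Math. Surveys Monogr. 160, Amer. Math. Soc., 2010.

[Ker] A. Kerr, *Tree approximation in quasi-trees*, Groups Geom. Dyn. 17 (2023).

[Le] F. Ledrappier, *Un champ markovien peut être d'entropie nulle et mélangeant*, C. R. Acad. Sci. Paris 287 (1978).

[OA1] OpenAI, *A smooth three-torus diffeomorphism with simple Lebesgue spectrum*, preprint, 2026, github.com/openai/math.

[OA2] OpenAI, *Rokhlin's multiple-mixing problem for one transformation*, preprint, 2026, github.com/openai/math.

[Os] D. Osin, *Acylindrically hyperbolic groups*, Trans. Amer. Math. Soc. 368 (2016).

[Se] B. Seward, *Positive entropy actions of countable groups factor onto Bernoulli shifts*, J. Amer. Math. Soc. 33 (2020).
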